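\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rank}{\operatorname{rank}}
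\newcommand{\corank}{\operatorname{corank}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Root numbers and abelian fibrations]{Root numbers and rational points on abelian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finiteness of Tate--Shafarevich groups implies Campana's conjecture on potential density of rational points for a large class of abelian fibrations with a section, in all dimensions. The base may be any unirational or abelian variety. Each simple factor is required to have one fiber whose reduction at one prime has odd toric rank. This covers the relative Jacobian of every very ample linear system on every smooth projective surface. For degenerating families over a rational base we also obtain density in the complex topology and, if the monodromy is irreducible modulo all primes, the Hilbert property. The points are supplied by a twisted root number which depends on a single place. The corresponding statement for Selmer groups is unconditional.
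\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

This paper concerns the rational points on the total space of an abelian scheme $\cA\to U$, such as the relative Jacobian of a family of curves. Here $U$ is a smooth connected variety over $\Qb\subset\bC$. Rational points on $\cA$ are {\it potentially dense} if $\cA(L)$ is Zariski dense for some number field $L$ over which $\cA$ is defined. Suppose that $U$ is dominated by the product of a projective space and an abelian variety. Then a smooth compactification of $\cA$ is special in the sense of F.~Campana, whose conjecture \cite{cam} predicts potential density, even though the Kodaira dimension may be positive. The problem is to find a dense set of fibers which have positive rank over one and the same number field.

Two methods have been used. The geometric method of F.~Bogomolov and Yu.~Tschinkel \cite{bt}, extended to abelian fibrations by B.~Hassett and Yu.~Tschinkel \cite{ht}, needs a non-torsion multisection which itself has many rational points. There is no known source of such multisections for general fibrations of positive Kodaira dimension. The arithmetic method, developed by D.~Rohrlich \cite{r1}, E.~Manduchi \cite{man}, H.~Helfgott \cite{he} and J.~Desjardins \cite{des} for elliptic surfaces over $\bQ$, looks for fibers with root number $-1$. The root number of a fiber involves the number of its bad primes. In general this method therefore needs Chowla's conjecture and the squarefree conjecture for binary forms, in addition to the parity conjecture.

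We use twisted root numbers instead, and our only hypothesis is the following.
\begin{quote}
(F)\quad Tate--Shafarevich groups of abelian varieties over number fields are finite.
\end{quote}
A proof of finiteness has recently been attributed to OpenAI; see the introduction of \cite{ge}, where it is applied. We have not examined that proof, so we keep (F) as an explicit assumption.

By the {\it toric rank} of an abelian variety at a non-Archimedean place we mean the dimension of the toric part of its reduction after a finite extension which makes it semistable. Let $\cA\to U$ have geometrically simple generic fiber. Consider the totally real fields $M\subseteq\End(\cA)\otimes\bQ$ which are fixed pointwise by the Rosati involution of some polarization; $M=\bQ$ is always one of them. We say that
\begin{itemize}
\item $\cA$ is {\it odd} if, for some such $M$, some fiber $\cA_t$ with $t\in U(\Qb)$ has toric rank an odd multiple of $[M:\bQ]$ at some place of $\Qb$;
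\item $\cA$ has an {\it odd degeneration} if, for some such $M$, there are a smooth curve $C$, a point $c\in C(\Qb)$ and a morphism $C\setminus\{c\}\to U$ such that the toric rank at $c$ of the pullback of $\cA$ is an odd multiple of $[M:\bQ]$.
\end{itemize}
The second property implies the first (Lemma \ref{l:degen}). For example, a family of curves with geometrically simple generic Jacobian has an odd degeneration as soon as it can be degenerated to an irreducible curve with one node. If $[M:\bQ]$ is the relative dimension of $\cA$, then every nonzero toric rank equals $[M:\bQ]$. Our main result is the following.

\begin{thm}\label{th:dense}
Assume {\rm (F)}. Let $U$ be dominated by $\bP^n\times B$, where $B$ is an abelian variety. Let $\cA\to U$ be isogenous to a fiber product of finitely many odd abelian schemes and a constant one. Then rational points on $\cA$ are potentially dense.
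\end{thm}

Over a rational base we can say more. Recall that a variety has the {\it Hilbert property} over $L$ if its set of $L$-points is not thin (\cite{se1}, \S3.1). P.~Corvaja and U.~Zannier \cite{cz} asked whether this follows, for simply connected varieties, from density of rational points.

\begin{thm}\label{th:strong}
Assume {\rm (F)}. Let $U$ be a dense open subset of $\bP^n$ and let $\cA\to U$ have an odd degeneration. Then there is a number field $L\subset\bC$ such that:
\begin{enumerate}[\rm (i)]
\item $\cA(L)$ is dense in $\cA(\bC)$ for the complex topology;
\item if $\pi_1(U(\bC))$ acts irreducibly on the $l$-torsion of a fiber for every prime $l$, then $\cA$ has the Hilbert property over $L$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:main}
Assume {\rm (F)}.
\begin{enumerate}[\rm (i)]
\item Let $S$ be any smooth projective surface over $\Qb$, let $H$ be a very ample divisor on $S$, and let $\cJ$ be the relative Jacobian of the family of smooth curves in $|H|$. Then rational points on $\cJ$ are potentially dense. If $S$ is simply connected, then over some number field they are dense in $\cJ(\bC)$ and do not form a thin set.
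\item Rational points are potentially dense on every elliptic fibration with a section over a base as in Theorem $\ref{th:dense}$, provided that its $j$-invariant is not a constant algebraic integer.
\end{enumerate}
\end{cor}

Our starting point is the work of D.~Rohrlich \cite{r3} and M.~Sabitova \cite{sab}. They exhibit Artin representations $\tau$, of Schur index $2$, whose local root numbers against the Jacobian of a curve of given genus are $1$ at every place, whatever the curve (\cite{sab}, Thm.~1.2). Such twists force no rational points. We want twists that are just as indifferent to the curve at every place {\it but one}. Let $\rho$ be a two-dimensional irreducible representation of a dihedral Galois group of order $2p$ over a number field $F$, and let $\eta=\det\rho$. Suppose that exactly one place $v$ has a noncyclic decomposition group, that $v\nmid p$, and that the abelian variety $A$ over $F$ is semistable at $v$ with toric rank $r$. Then the global root numbers satisfy
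\begin{equation}\label{eq:sign}
W(A,\rho)=(-1)^r\cdot W(A,1\oplus\eta).
\end{equation}
The other bad primes of $A$, which cannot be controlled in a family, have disappeared from this formula. If $r$ is odd, one of the two twists should have positive rank. We prove this for Selmer groups, with no hypothesis.

\begin{thm}\label{th:selmer}
Let $F$ be a number field, $v$ a finite place of $F$, $M$ a totally real field with ring of integers $\cO_M$, and $d,m$ positive integers. There exist a prime $p$ and a finite extension $L$ of $F$ such that
$$
\corank_{\bZ_p}\Sel_{p^\infty}(A/L)\geq m
$$
for every abelian variety $A$ over $F$ satisfying the following conditions:
\begin{enumerate}[\rm (a)]
\item $A$ has a polarization of degree dividing $d$;
\item there is an embedding $M\subseteq\End_F(A)\otimes\bQ$, fixed pointwise by the Rosati involution, such that $d\cO_M\subseteq\End_F(A)$;
\item $A$ is semistable at $v$, with toric rank an odd multiple of $[M:\bQ]$.
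\end{enumerate}
\end{thm}

The comparison of Selmer ranks used here is not new. It is the theory of arithmetic local constants of B.~Mazur and K.~Rubin \cite{mr}, together with a theorem of J.~Nekov\'a\v r \cite{ne}. Growth of Selmer groups in dihedral extensions is studied in \cite{mr} and by T.~and V.~Dokchitser \cite{dd2}. The idea of making unknown primes cancel in a noncyclic extension appears in \cite{dd1}. What we exploit is that $L$ is independent of $A$, while (c) is a $v$-adically open condition in any family. Under (F) the corank in Theorem \ref{th:selmer} equals the rank of $A(L)$, and (F) is used nowhere else. Theorem \ref{th:dense} then follows by approximation on the base. For Theorem \ref{th:strong} we also use that $m$ is arbitrary. A large rank excludes proper real subtori by a transcendence theorem of M.~Waldschmidt \cite{wa1}, and it excludes \'etale covers of the fibers by a counting argument. Ramified covers of the fibers are handled by the theorem of P.~Corvaja, J.~Demeio, A.~Javanpeykar, D.~Lombardo and U.~Zannier \cite{cdjlz}.

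We do not prove Campana's conjecture for all abelian fibrations. Those without a section are not treated, and Remark \ref{r:limit} shows that root numbers say nothing about certain families which are not odd.

\smallskip
The local root numbers are computed in Section \ref{s:local}. Section \ref{s:selmer} contains the proof of Theorem \ref{th:selmer}. Theorems \ref{th:dense} and \ref{th:strong} are deduced from it in Sections \ref{s:dense} and \ref{s:strong}, and Corollary \ref{c:main} is proved in Section \ref{s:cor}. Two lemmas needed to construct $p$ and $L$ are placed in Appendix \ref{ap:a}. Appendix \ref{ap:b} collects the lemmas on abelian schemes.

\section{Local case}\label{s:local}

\subsection{General facts and notation}\label{sub:gen}
We write $G_K$ for the absolute Galois group of a field $K$. Let $p$ be an odd prime, $\zeta$ a primitive $p$-th root of unity, $\cO=\bZ_p[\zeta]$, and $\varpi=1-\zeta$, so that $\cO/\varpi=\bF_p$. Let
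$$
D=\langle\sigma,s\mid\sigma^p=s^2=1,\ s\sigma s=\sigma^{-1}\rangle,
$$
and define $\rho,\rho_0:D\to\GL_2(\cO)$ by
$$
\rho(\sigma)=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad
\rho_0(\sigma)=1,\qquad
\rho(s)=\rho_0(s)=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Both representations preserve the perfect symmetric form $x_1y_2+x_2y_1$, and they coincide modulo $\varpi$. If $\eta$ is the nontrivial quadratic character of $D$, then $\rho_0\cong1\oplus\eta$ and $\det\rho=\det\rho_0=\eta$. In characteristic zero $\rho$ is absolutely irreducible.

In the rest of this section $K$ is a finite extension of $\bQ_l$ with $l\neq p$. Let $I\subset G_K$ be the inertia group and $\Phi$ an inverse Frobenius element. We call a $p$-adic representation $V$ of $G_K$ {\it symplectic} if it has a nondegenerate alternating pairing with values in the cyclotomic character. We identify $V$ with the associated representation of the Weil--Deligne group, viewed over $\bC$. Let $N$ be its monodromy operator and $V^{ss}$ the semisimplification of the underlying representation of the Weil group. All $\epsilon$-factors are taken with respect to the self-dual Haar measure. We recall that for any representation $V$ of the Weil--Deligne group
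\begin{gather}
\epsilon(V)=\epsilon(V^{ss})\cdot\det\bigl(-\Phi\mid V^I/(\ker N)^I\bigr),\label{eq:mon}\\
\epsilon(V\oplus V^*(1))=\det V(-1)\label{eq:hyp}
\end{gather}
(\cite{ta}, \S\S3--4; \cite{r2}, \S\S11--12). If $V$ is symplectic, then $\epsilon(V)=\pm1$, and this sign is the root number $W(V)$. Given a homomorphism $G_K\to D$, the twists $V\otimes\rho$ and $V\otimes\rho_0$ of a symplectic $V$ are again symplectic.

\subsection{Case of a cyclic decomposition group}

\begin{lem}\label{l:cyclic}
Let $V$ be symplectic and let the image of $G_K\to D$ lie in $\langle\sigma\rangle$. Then $W(V\otimes\rho)=W(V\otimes\rho_0)=1$.
\end{lem}

\begin{proof}
Each of $\rho$, $\rho_0$ restricts to $\chi\oplus\chi^{-1}$ for a character $\chi$ with $\chi^p=1$. By \eqref{eq:hyp} the root number equals $\det(V\otimes\chi)(-1)$. This is $1$, because $\det V$ is unramified and $\chi$ has odd order.
\end{proof}

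\subsection{Case of a dihedral decomposition group}
For the full Tate module of a Jacobian the next lemma can also be read off from \cite{sab}, Cor.~2.16. We need it for direct summands of Tate modules.

\begin{lem}\label{l:dihedral}
Let $V$ be a symplectic representation of $G_K$ on which $I$ acts unipotently. Let $G_K\to D$ be surjective and map $I$ onto $\langle\sigma\rangle$. Then
$$
W(V\otimes\rho)=1,\qquad W(V\otimes\rho_0)=(-1)^{\rank N}.
$$
\end{lem}

\begin{proof}
The representation $V^{ss}$ is unramified and symplectic, so $V^{ss}\cong V_1\oplus V_1^*(1)$ with $V_1$ unramified. Let $\tau$ be $\rho$ or $\rho_0$. Since $\det\tau=\eta$ is unramified, \eqref{eq:hyp} gives
$$
\epsilon(V^{ss}\otimes\tau)=\det(V_1\otimes\tau)(-1)=1.
$$
Put $X=V/\ker N$. By \eqref{eq:mon} we get $W(V\otimes\tau)=\det(-\Phi\mid X\otimes\tau^I)$. As $\rho^I=0$, the first formula follows. As $\rho_0^I=1\oplus\eta$ and $\eta(\Phi)=-1$, we have
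$$
W(V\otimes\rho_0)=(-1)^{\dim X}\cdot\det(\Phi\mid X)^2.
$$
Finally, $(x,y)\mapsto\langle x,Ny\rangle$ is a nondegenerate $\Phi$-invariant form on $X$. Hence $\det(\Phi\mid X)^2=1$.
\end{proof}

\begin{lem}\label{l:rankN}
Let $A$ be a semistable abelian variety over $K$ of toric rank $r$, and let $M\subseteq\End_K(A)\otimes\bQ$ be a field in which $p$ splits completely. If $e$ is a primitive idempotent of $M\otimes\bQ_p$, then $N$ has rank $r/[M:\bQ]$ on $eV_p(A)$.
\end{lem}

\begin{proof}
Let $Y$ be the lattice of rank $r$ in the rigid uniformization of $A$. There is an isomorphism $V_p(A)/\ker N\cong Y\otimes\bQ_p$, functorial in $A$ (\cite{ray}; cf.~\cite{sab}, Prop.~2.10). Since $Y\otimes\bQ$ is a vector space over $M$, the module $Y\otimes\bQ_p$ is free of rank $r/[M:\bQ]$ over $M\otimes\bQ_p$.
\end{proof}

\section{Proof of Theorem \ref{th:selmer}}\label{s:selmer}

Let $F$ be a number field. Let $T_1$ and $T_2$ be free $\cO$-modules of finite rank with continuous actions of $G_F$ and perfect equivariant alternating pairings into $\cO(1)$. Assume that the representations $V_i=T_i[1/p]$ are unramified almost everywhere, are de Rham above $p$, and have no nonzero invariants. Suppose that $T_1/\varpi$ and $T_2/\varpi$, with their pairings, are identified with one module $\overline T$. For a finite place $w$ let $\cF_{i,w}\subseteq H^1(F_w,\overline T)$ be the image of the Bloch--Kato subgroup $H^1_f(F_w,T_i)$, and put
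$$
\delta_w=\dim_{\bF_p}\cF_{1,w}/(\cF_{1,w}\cap\cF_{2,w}).
$$
We use the following known result.

\begin{thm}[Mazur--Rubin, Nekov\'a\v r]\label{th:mrn}
In this situation:
\begin{enumerate}[\rm (i)]
\item $\dim H^1_f(F,V_1)-\dim H^1_f(F,V_2)\equiv\sum_w\delta_w\pmod 2$;
\item if $w\nmid p$, then $(-1)^{\delta_w}=W(V_1|_{G_{F_w}})/W(V_2|_{G_{F_w}})$.
\end{enumerate}
\end{thm}

\noindent
Part (i) is \cite{mr}, Thm.~1.4, combined with Flach's pairing \cite{fl}. Indeed, since $p$ is odd, that pairing is alternating. Hence $\dim H^1_f(F,V_i)+\dim H^0(F,\overline T)$ has the same parity as the dimension of the Selmer group of $\overline T$ defined by the $\cF_{i,w}$. Part (ii) is the main local theorem of \cite{ne}.

Assume now that $\zeta+\zeta^{-1}\in F$, and that $v\nmid p$ is a place which is inert in the quadratic extension $F(\zeta)$. We call $a\in F^\times$ {\it admissible} if
\begin{itemize}
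\item $a$ is not a $p$-th power in $F$;
\item $a$ is a $p$-th power in $F_w$ for all $w\mid p$;
\item $p\mid w(a)$ for all finite $w\neq v$ which do not split in $F(\zeta)$.
\end{itemize}
For such an element we identify $\Gal(F(\zeta,a^{1/p})/F)$ with $D$ and write $\rho_a$ for the resulting representation $\rho$ of $G_F$. The representation $\rho_0$ of $G_F$ does not depend on $a$.

Let $A$ satisfy (a)--(c) of Theorem \ref{th:selmer}, and suppose that $p\nmid d$ and that $p$ splits completely in $M$. Fix a primitive idempotent $e\in\cO_M\otimes\bZ_p$, and put $T=eT_p(A)$ and $V=T[1/p]$. The polarization gives a perfect alternating pairing on $T_p(A)$ for which $e$ is self-adjoint, so its restriction to $T$ is perfect. For $\tau=\rho_0$ or $\rho_a$ put
$$
h(\tau)=\dim H^1_f(F,V\otimes\tau).
$$

\begin{prop}\label{p:parity}
Let $a$ be admissible. Then $h(\rho_a)-h(\rho_0)$ is odd if $p\nmid v(a)$, and even if $p\mid v(a)$.
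\end{prop}

\begin{proof}
We apply Theorem \ref{th:mrn} to $T_1=T\otimes\rho_a$ and $T_2=T\otimes\rho_0$. There are no invariants, since $V$ is pure of weight $-1$. Every finite place $w$ falls under one of three cases.

First, let $w\mid p$, or let $w\nmid p$ be inert in $F(\zeta)$ with $p\mid w(a)$. Then $a$ is a $p$-th power in $F_w$. For $w\mid p$ this was assumed. For the other places the residue field has order congruent to $-1$ modulo $p$, so that all units of $F_w$ are $p$-th powers. Hence a decomposition group at $w$ has order at most $2$ in $D$, and it can be chosen inside $\langle s\rangle$. On this subgroup $\rho=\rho_0$. Thus $\cF_{1,w}=\cF_{2,w}$ and $\delta_w=0$.

Second, let $w\nmid p$ split in $F(\zeta)$. Then $\delta_w$ is even by Lemma \ref{l:cyclic} and Theorem \ref{th:mrn}(ii).

Since $a$ is admissible, the only remaining case is $w=v$ with $p\nmid v(a)$. Here the decomposition group is $D$ and the inertia group is $\langle\sigma\rangle$. By Lemma \ref{l:rankN} and (c), the operator $N$ has odd rank on $V$. Hence $\delta_v$ is odd by Lemma \ref{l:dihedral} and Theorem \ref{th:mrn}(ii).
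\end{proof}

\begin{proof}[Proof of Theorem \ref{th:selmer}]
Let $q$ be the order of the residue field of $v$. By Lemma \ref{l:prime} there is an odd prime $p\nmid dq$ which splits completely in $M$ and modulo which $q$ has even order. The decomposition group of $v$ in $\Gal(F(\zeta)/F)\subseteq\bF_p^\times$ is generated by $q$, so it contains $-1$. Replace $F$ by the fixed field of $-1$ in $F(\zeta)$, and $v$ by a place above it. Conditions (a)--(c) are preserved, and now $\zeta+\zeta^{-1}\in F$ and $v$ is inert in $F(\zeta)$.

Take $a_0,\ldots,a_m$ as in Lemma \ref{l:elements} and put
$$
L=F(\zeta,a_0^{1/p},\ldots,a_m^{1/p}).
$$
Neither $p$ nor $L$ depends on $A$. By Proposition \ref{p:parity}, for $1\leq i\leq m$ the numbers $h(\rho_{a_i})$ and $h(\rho_{a_0a_i})$ have opposite parities, so one of them is nonzero. These $2m$ representations of $\Gal(L/F)$ are irreducible and self-dual, and they have distinct kernels. For each of them, say $\tau$, we have
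$$
H^1_f(F,V\otimes\tau)=\bigl(H^1_f(L,V)\otimes\tau\bigr)^{\Gal(L/F)}.
$$
Thus at least $m$ distinct irreducible representations occur in $H^1_f(L,V)\otimes_{\bZ_p}\cO$. It remains to note that $H^1_f(L,V)$ is a summand of $H^1_f(L,V_p(A))$, whose dimension is the corank of $\Sel_{p^\infty}(A/L)$ (\cite{bk}, Ex.~3.11).
\end{proof}

\section{Proof of Theorem \ref{th:dense}}\label{s:dense}

For every odd abelian scheme we fix a field $M$ and a polarization as in the definition. A {\it field of definition} is a number field over which the scheme, the polarization and the action of $M$ are defined. A fiber is {\it odd at} a place if its toric rank there is an odd multiple of $[M:\bQ]$. Conditions (a) and (b) of Theorem \ref{th:selmer} hold for all fibers with one integer $d$, so that theorem gives the following.

\begin{prop}\label{p:rank}
Assume {\rm (F)}. Let $F$ be a field of definition of an odd abelian scheme $\cA\to U$, let $v$ be a finite place of $F$, and let $m\geq1$. There is a finite extension $L$ of $F$ such that $\rank\cA_t(L)\geq m$ for every $t\in U(F)$ for which $\cA_t$ is semistable and odd at $v$.\qed
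\end{prop}

\begin{proof}[Proof of Theorem \ref{th:dense}]
Potential density passes to the target of a dominant map. A constant factor $A_0$ can be absorbed in the base, by replacing $U$ with $U\times A_0$ and $B$ with $B\times A_0$. So we may assume that
$$
\cA=\cA_1\times_U\dots\times_U\cA_k
$$
with all $\cA_i$ odd. By Lemma \ref{l:simult} we may also assume that $U$ is open in $\bP^n\times B$, and that there is a point $b\in U(\Qb)$ such that each $\cA_{i,b}$ is odd at some place $v_i$.

Choose a common field of definition $F$ so large that $b\in U(F)$, that each $\cA_{i,b}$ is semistable over $F$, and that $B(F)$ is Zariski dense in $B$. The last condition can be met because rational points on abelian varieties are potentially dense \cite{ht}. Let $\Sigma$ be the set of $t\in U(F)$ such that $\cA_{i,t}$ is semistable and odd at $v_i$ for every $i$. By Lemma \ref{l:const}, $\Sigma$ contains all $F$-points which are close enough to $b$ at $v_1,\ldots,v_k$.

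The $F$-points of $\bP^n$ which are close to a given one at finitely many places are Zariski dense. The same is true for $B$. Indeed, $\prod_iB(F_{v_i})$ is profinite, so these points include a coset of a subgroup of finite index in $B(F)$. Hence $\Sigma$ is Zariski dense in $U$.

Apply Proposition \ref{p:rank} to each pair $(\cA_i,v_i)$ with $m=1$, and let $L$ be the compositum of the resulting fields. For $t\in\Sigma$ the Zariski closure $H_{i,t}$ of $\cA_{i,t}(L)$ is an algebraic subgroup of positive dimension. The Zariski closure $Z$ of $\cA(L)$ contains $H_{1,t}\times\dots\times H_{k,t}$ for all $t\in\Sigma$. By Lemma \ref{l:subgroups} we conclude that $Z=\cA$.
\end{proof}

\section{Proof of Theorem \ref{th:strong}}\label{s:strong}

\subsection{General facts and notation}
Let $g$ be the relative dimension of $\cA$ and let $F$ be a field of definition. We need three standard facts about thin sets.
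\begin{enumerate}[(H1)]
\item If $L/F$ is finite, then a thin subset of $\bP^n(L)$ meets $\bP^n(F)$ in a thin set (\cite{se1}, Prop.~3.2.1).
\item The complement of a thin subset of $\bP^n(F)$ is dense in $\prod_{w\in S}\bP^n(F_w)$ for every finite set $S$ of places (\cite{ek}; \cite{se1}, \S3.5).
\item For $t\in U(F)$ outside a thin set, $\cA_t$ has the same geometric endomorphism algebra as the generic fiber (\cite{se2}, \S10.6; \cite{no}). In particular, $\cA_t$ is geometrically simple.
\end{enumerate}

We take $F$ to be Galois over $\bQ$ and to contain both $\sqrt{-1}$ and the field $F_0$ of Lemma \ref{l:degen}. Let $v$ be a place over a large prime which splits completely in $F$, and let $\bar v\neq v$ be its image under complex conjugation. By Lemmas \ref{l:const} and \ref{l:degen} there is a nonempty open set $\Omega_v\subseteq U(F_v)$ over which the fibers are semistable and odd. A fixed fiber has good reduction at almost all places. So there is also a nonempty open set $\Omega_{\bar v}\subseteq U(F_{\bar v})$ over which the fibers have good reduction.

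Suppose that $\pi_1(U(\bC))$ is generated by $\nu$ elements. Let $L\subset\bC$ be given by Proposition \ref{p:rank} with
$$
m=\max(8g^2,\ 2g\nu+1).
$$
Thus $\rank\cA_t(L)\geq m$ for all $t\in U(F)\cap\Omega_v$.

\subsection{Density in the complex topology}
The use of transcendence theory for such questions is due to M.~Waldschmidt \cite{wa2}. We need the following case of his theorem on analytic subgroups.

\begin{thm}[\cite{wa1}]\label{th:wald}
Let $G$ be an abelian variety of dimension $d$ over $\Qb$, and let $\Gamma\subset G(\Qb)$ be a finitely generated subgroup which lies in the image under $\exp$ of a complex hyperplane of $\Lie G(\bC)$. Then there is an abelian subvariety $G'\neq G$ such that the image of $\Gamma$ in $G/G'$ has rank at most $2(d-1)\dim(G/G')$.
\end{thm}

\begin{lem}\label{l:complex}
Let $A$ be a simple abelian variety of dimension $g$ over $\Qb$ which is not isogenous to its complex conjugate $\bar A$. Then every finitely generated subgroup $\Gamma\subset A(\Qb)$ of rank at least $8g^2$ is dense in $A(\bC)$.
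\end{lem}

\begin{proof}
Suppose not. Then a nontrivial continuous character of $A(\bC)$ is trivial on $\Gamma$. Passing to a subgroup of finite index, we may assume that $\Gamma\subset\exp H$ for a real hyperplane $H\subset\Lie A(\bC)$. Put $G=A\times\bar A$ and $\tilde\Gamma=\{(P,\bar P):P\in\Gamma\}$. The vectors $(u,\bar u)$ with $u\in H$ span a complex subspace of $\Lie G(\bC)$ of dimension at most $2g-1$. Hence Theorem \ref{th:wald} applies to $\tilde\Gamma$.

By our assumptions $G'$ is one of $0$, $A\times0$ and $0\times\bar A$. In each case $\tilde\Gamma$ injects into $G/G'$. Therefore $\rank\Gamma\leq2(2g-1)\cdot2g<8g^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}{\rm (i)}]
Consider the points $t\in U(F)\cap\Omega_v\cap\Omega_{\bar v}$ for which $A=\cA_t$ is geometrically simple. Since $F\not\subset\bR$, they are dense in $U(\bC)$ by (H2) and (H3). For such a point $\bar A$ has good reduction at $v$, whereas $A$ has positive toric rank there. So $A$ and $\bar A$ are not isogenous over $\Qb$, and $A(L)$ is dense in $A(\bC)$ by Lemma \ref{l:complex}. As the map $\cA(\bC)\to U(\bC)$ is open, the assertion follows.
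\end{proof}

\subsection{The Hilbert property}
Ramified covers of a single abelian variety are dealt with by the following result.

\begin{thm}[\cite{cdjlz}, Thm.~1.3]\label{th:cdjlz}
Let $A$ be an abelian variety over a number field $L$, and let $\Gamma\subseteq A(L)$ be a Zariski dense subgroup. Let $f_i:Y_i\to A$ be finitely many finite surjective ramified morphisms, with $Y_i$ normal and geometrically integral. Then $\Gamma\setminus\bigcup_if_i(Y_i(L))$ is Zariski dense in $A$.
\end{thm}

For \'etale covers we use the next lemma. Let $\kappa_l:\cA_t(L)/l\hookrightarrow H^1(L,\cA_t[l])$ denote the Kummer map.

\begin{lem}\label{l:ram}
Let $U'\subseteq U_L$ be a dense open subset, and let $c\in H^1(U',\cA[l])$ be a class which does not extend to $U_L$. Then for infinitely many places $w$ of $F$ there is a nonempty open set $\Omega_w\subseteq U(F_w)$ such that every $t\in U(F)\cap\Omega_w$ lies in $U'$ and $c(t)$ is not in the image of $\kappa_l$.
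\end{lem}

\begin{proof}
By purity, $c$ has a nonzero residue along some prime divisor of $U_L$. Remove from $U_L$ the singular locus of this divisor and the other components of $U_L\setminus U'$. Then spread out over a ring of $S$-integers of $L$ in which $l$ is invertible. We obtain a smooth scheme $\cU$ over which $\cA$ extends, a smooth connected relative divisor $\cD\subset\cU$, and a class $c\in H^1(\cU\setminus\cD,\cA[l])$. The residue of $c$ is a nonzero section of the locally constant sheaf $\cA[l](-1)$ on $\cD$, so it vanishes nowhere.

Let $L'\supseteq L$ be the residue field of a closed point of $\cD_L$. Let $w$ be a place of $F$ which splits completely in $L'$, and choose a place $w'$ of $L$ over it, so that $L_{w'}=F_w$. For almost all such $w$ the divisor $\cD$ has a point over the ring of integers $\cO_w$. Let $\Omega_w$ be the set of points of $\cU(\cO_w)$ at which a local equation of $\cD$ has valuation $1$. It is open, and it is nonempty because $\cU$ and $\cD$ are smooth.

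A point $t\in\Omega_w$ meets $\cD$ transversally, so $c(t)$ has nonzero residue; that is, $c(t)$ is ramified at $w'$. But $\cA_t$ has good reduction at $w'\nmid l$, so all classes in the image of $\kappa_l$ are unramified at $w'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}{\rm (ii)}]
Let $Z\neq\cA_L$ be a closed subset. Let $f_i:Y_i\to\cA_L$ be finitely many dominant generically finite morphisms of degree at least $2$, with $Y_i$ geometrically integral. We must find a point of $\cA(L)$ outside $Z$ and all the sets $f_i(Y_i(L))$. After enlarging $Z$ we may assume that each $Y_i$ is normal and each $f_i$ is finite. Let $\xi$ be the generic point of $U_L$ and $\bar\xi$ a geometric point over it. Each $Y=Y_i$ is of one of three types.

{\it Type $1$: $Y_{\bar\xi}$ is disconnected.} Then $Y\to U_L$ factors through a geometrically integral finite cover of $U_L$ of degree at least $2$. Hence $Y(L)$ lies over a thin subset of $U(L)$.

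{\it Type $2$: $Y_{\bar\xi}$ is connected and ramified over $\cA_{\bar\xi}$.} Then for $t$ in a dense open subset of $U_L$, the cover $Y_t\to\cA_t$ satisfies the assumptions of Theorem \ref{th:cdjlz}.

{\it Type $3$: $Y_{\bar\xi}$ is connected and \'etale over $\cA_{\bar\xi}$.} This cover corresponds to a Galois stable open subgroup of $\hat T=\prod_lT_l(\cA_{\bar\xi})$. By the irreducibility assumption and Nakayama's lemma, every stable lattice in $T_l$ is of the form $l^jT_l$. So the subgroup is $e\hat T$ for an integer $e\geq2$, and $Y_\xi$ is an $\cA_\xi[e]$-torsor over $\cA_\xi$. Passing to a quotient of $Y$ only enlarges its set of images, so we may assume that $e$ is a prime $l$. Over $\bar\xi$ the torsor is isomorphic to multiplication by $l$. Hence the two differ by a class in $H^1(\xi,\cA[l])$. It follows that there are a dense open set $U'\subseteq U_L$ and a class $c\in H^1(U',\cA[l])$ such that, for $t\in U'(L)$ and $P\in\cA_t(L)$,
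\begin{equation}\label{eq:lift}
P\text{ lifts to }Y(L)\quad\Longleftrightarrow\quad\kappa_l(P)=c(t).
\end{equation}

Few of these classes $c$ extend to $U_L$. Indeed, $H^0(U_{\Qb},\cA[l])=0$ by irreducibility, so $H^1(U_L,\cA[l])$ injects into $H^1(U_{\Qb},\cA[l])$. A cocycle is determined by its values on generators of the fundamental group. Therefore
\begin{equation}\label{eq:bound}
\#H^1(U_L,\cA[l])\leq l^{2g\nu}<l^m.
\end{equation}

For each cover of type 3 whose class does not extend to $U_L$, choose a set $\Omega_w$ as in Lemma \ref{l:ram}, using distinct places $w\neq v$. By (H1)--(H3) there is a point $t\in U(F)$ with the following properties:
\begin{itemize}
\item $t$ lies in $\Omega_v$, in all the chosen $\Omega_w$, and in the dense open subsets arising from types 2 and 3;
\item $t$ lies outside the thin sets arising from type 1;
\item $\cA_t$ is geometrically simple and $Z_t\neq\cA_t$.
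\end{itemize}
Put $\Gamma=\cA_t(L)$. It has rank at least $m$. No point of $\Gamma$ lifts to a cover of type 1, or to a cover of type 3 whose class does not extend.

Let $e_0$ be the product of the distinct primes $l$ attached to the other covers of type 3. For each such $l$ the group $\Gamma/l\Gamma$ has at least $l^m$ elements. By \eqref{eq:lift} and \eqref{eq:bound}, some coset of $l\Gamma$ has no point which lifts to one of the covers attached to $l$. By the Chinese remainder theorem, some coset $P_0+e_0\Gamma$ has no point which lifts to a cover of type 3.

The group $e_0\Gamma$ is infinite, hence Zariski dense in the simple abelian variety $\cA_t$. Apply Theorem \ref{th:cdjlz} to this group and to the covers of type 2 translated by $-P_0$. We find a Zariski dense set of points of $P_0+e_0\Gamma$ which lift to none of the $Y_i$. One of them lies outside $Z_t$.
\end{proof}

\section{Proof of Corollary \ref{c:main}}\label{s:cor}

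\begin{proof}[Proof of Corollary \ref{c:main}]
(i) Let $U\subseteq|H|$ parametrize the smooth curves, and let $C$ be one of them. The scheme $\cJ$ is isogenous to $\Alb(S)\times\cP$, where $\cP$ is the identity component of the kernel of $\cJ\to\Alb(S)\times U$. The first rational homology group of a fiber of $\cP$ is $E_{\bQ}=E\otimes\bQ$, where
$$
E=\ker\bigl(H_1(C,\bZ)\to H_1(S,\bZ)\bigr).
$$
If $E=0$, then $\cJ$ is isogenous to a constant scheme, which is zero when $S$ is simply connected, and the assertions are clear. So let $E\neq0$.

We recall the following facts from Lefschetz theory (\cite{vo}, Ch.~2 and 3). The group $E$ is generated by the vanishing cycles of a Lefschetz pencil. Up to sign these form one monodromy orbit. The monodromy group is generated by the maps $x\mapsto x\pm\langle x,\delta\rangle\delta$, where $\delta$ is a vanishing cycle. The intersection form is nondegenerate on $E_{\bQ}$.

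Let $E'\neq0$ be a monodromy stable subspace of $E_{\bQ}$. It contains a vector $x$ with $\langle x,\delta\rangle\neq0$ for some $\delta$. Hence it contains $\delta$, and so all vanishing cycles. Thus $E_{\bQ}$ is irreducible.

Now let $E'\neq0$ be stable only under a subgroup of finite index. That subgroup contains a power of each of the above transvections. So $E'$ contains some $\delta$, and together with $\delta$ it contains every vanishing cycle $\delta'$ with $\langle\delta,\delta'\rangle\neq0$. The span of the vanishing cycles in $E'$ is then stable under the whole monodromy group, and $E'=E_{\bQ}$. It follows that the generic fiber of $\cP$ is geometrically simple.

At a singular member of the pencil the local monodromy on $E_{\bQ}$ is a nontrivial transvection, so the toric rank is $1$. Thus $\cP$ has an odd degeneration, and Theorem \ref{th:dense} applies to $\cJ$.

If $S$ is simply connected, then $\cJ=\cP$ and $E=H_1(C,\bZ)$ is unimodular. The argument for irreducibility then works on $E/lE$ for every prime $l$. Hence both parts of Theorem \ref{th:strong} apply.

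(ii) Over a dense open subset of the base the fibration is an abelian scheme. An elliptic curve has toric rank $1$ exactly at the places where its $j$-invariant is not integral. If $j$ is not constant, then it is not constant on some curve in the base, and a pole of $j$ on the completion of this curve gives an odd degeneration. If $j$ is constant and not an algebraic integer, then every fiber is odd at some place. In both cases Theorem \ref{th:dense} applies.
\end{proof}

\begin{rem}\label{r:limit}
Some assumption such as oddness is needed in any argument based on root numbers. Let $E$ be an elliptic curve with everywhere good reduction over a number field $F$ containing the eighth roots of unity. Then $F$ is totally imaginary, with an even number of infinite places. Let $\tau$ be a self-dual Artin representation of $G_F$. By \eqref{eq:hyp} the local root number of $E\otimes\tau$ at a finite place $w$ is $\det\tau_w(-1)$, and the product of these numbers is $1$ by reciprocity. Each infinite place contributes $(-1)^{\dim\tau}$ (\cite{sab}, Lemma 3.1). Hence $W(E,\tau)=1$. The same holds over every finite extension of $F$, and for every quadratic twist of $E$. So in a family of quadratic twists of $E$, all twisted root numbers of all fibers are equal to $1$.
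\end{rem}

\appendix

\section{}\label{ap:a}

\begin{lem}\label{l:prime}
Let $M$ be a totally real field and $q\geq2$ an integer. There are infinitely many primes $p$ which split completely in $M$ and modulo which $q$ has even order.
\end{lem}

\begin{proof}
We may assume that $M\subset\bR$ is Galois over $\bQ$. Let $\alpha_j$ be the positive real root of $x^{2^j}-q$, and let $M_j$ be the field generated over $M$ by the $2^j$-th roots of unity. If $\alpha_j\in M_j$, then the real field $M(\alpha_j)$ is Galois over $M$. The conjugates of $\alpha_j$ over $M$ are then among $\pm\alpha_j$, so $\alpha_{j-1}=\alpha_j^2\in M$. Considering the valuation at a prime over $q$, we see that this fails for large $j$.

Fix $j$ with $\alpha_j\notin M_j$. By Chebotarev's theorem there are infinitely many primes $p$ which split completely in $M_j$ but not in $M_j(\alpha_j)$. For almost all of them $q$ is not a $2^j$-th power modulo $p$. Every element of odd order in $\bF_p^\times$ is such a power, so $q$ has even order.
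\end{proof}

In the next lemma we keep the assumptions on $F$, $p$ and $v$ made before Proposition \ref{p:parity}.

\begin{lem}\label{l:elements}
For every $m$ there are $a_0,\ldots,a_m\in F^\times$, independent modulo $p$-th powers, such that $p\nmid v(a_0)$ and such that, for $1\leq i\leq m$, we have $p\mid v(a_i)$ and both $a_i$ and $a_0a_i$ are admissible.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be a modulus supported above $p$ such that every $a\equiv1\pmod{\mathfrak m}$ is a $p$-th power in $F_w$ for all $w\mid p$. Let $R$ be the ray class group of conductor $\mathfrak m$ modulo $p$-th powers. Its class field has odd degree over $F$, so it is linearly disjoint from the quadratic extension $F(\zeta)$. By Chebotarev's theorem every class of $R$ contains infinitely many primes which split in $F(\zeta)$.

Choose distinct such primes $w_0,\ldots,w_m$ so that the ideals $vw_0,w_1,\ldots,w_m$ are trivial in $R$. Then there are elements $a_i\equiv1\pmod{\mathfrak m}$ and fractional ideals $\mathfrak b_i$ with
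$$
(a_0)=vw_0\mathfrak b_0^p,\qquad(a_i)=w_i\mathfrak b_i^p\quad(1\leq i\leq m).
$$
The valuations at $w_0,\ldots,w_m$ show that the $a_i$ are independent modulo $p$-th powers. The remaining assertions follow from these factorizations and the choice of $\mathfrak m$.
\end{proof}

\section{}\label{ap:b}

\begin{lem}\label{l:const}
Let $\cA\to U$ be an abelian scheme over a variety defined over a finite extension $K$ of $\bQ_l$. The toric rank of $\cA_t$ and the property of being semistable are locally constant on $U(K)$.
\end{lem}

\begin{proof}
Both are determined by the representation of $G_K$ on $V_p(\cA_t)$ for a prime $p\neq l$. By M.~Kisin's theorem \cite{ki}, the isomorphism class of this representation is locally constant in $t$.
\end{proof}

\begin{lem}\label{l:degen}
Let $\cA\to U$ have an odd degeneration. There is a field of definition $F_0$ such that, for every finite extension $F$ of $F_0$ and almost every place $w$ of $F$, some fiber over $U(F_w)$ is semistable and odd. In particular, $\cA$ is odd.
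\end{lem}

\begin{proof}
Let $(C,c)$ be as in the definition, and let $r$ be the toric rank at $c$. Replace $C$ by a ramified cover and shrink it around $c$. By the semistable reduction theorem we may then assume that the pullback of $\cA$ extends to a semi-abelian scheme $\cG$ over $C$. Spread out over a ring of $S$-integers of a number field $F_0$. For large $S$ we obtain a smooth relative curve $\cC$ with a section $c$, and a semi-abelian scheme $\cG$ over $\cC$ whose fibers along $c$ all have toric part of dimension $r$.

If $w$ does not lie over $S$, Hensel's lemma gives a point $x\in\cC(\cO_w)$ which is different from $c$ and has the same reduction. Then $x^*\cG$ is a semi-abelian model of a fiber of $\cA$, which is therefore semistable of toric rank $r$. We can take $x$ in the henselization of the local ring at $w$, so that it is algebraic. This gives the last assertion.
\end{proof}

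\begin{lem}\label{l:simult}
Let $\cA_1,\ldots,\cA_k$ be odd abelian schemes over $U$, and let $f:U_1\to U$ be a dominant morphism of smooth connected varieties. There is a point $b\in U_1(\Qb)$ such that each $\cA_{i,f(b)}$ is odd at some place.
\end{lem}

\begin{proof}
Let $F$ be a number field over which all the data are defined, and over which each $\cA_i$ has a fiber that is odd at a place $u_i$. By Lemma \ref{l:const} the odd fibers of $\cA_i$ are parametrized by a nonempty open subset of $U(F_{u_i})$. As $U$ is smooth, this subset is Zariski dense, so it meets the image of $f$. Thus $f^*\cA_i$ has an odd fiber over a finite extension of $F_{u_i}$. After enlarging $F$ we get distinct places $v_1,\ldots,v_k$ and nonempty open sets $\Omega_i\subseteq U_1(F_{v_i})$ over which the fibers of $f^*\cA_i$ are odd.

After shrinking $U_1$ there is a finite \'etale map $\pi$ from $U_1$ onto an open subset of an affine space $\bA^d$. The sets $\pi(\Omega_i)$ are open and nonempty. By Hilbert's irreducibility theorem with weak approximation \cite{ek}, there is a point $x\in\bA^d(F)$ which lies in all of them and whose fiber $\pi^{-1}(x)$ is a single closed point $b$. For each $i$, some embedding of the residue field of $b$ into $F_{v_i}$ carries $b$ into $\Omega_i$. It defines a place at which $\cA_{i,f(b)}$ is odd.
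\end{proof}

\begin{lem}\label{l:subgroups}
Let $\cA_1,\ldots,\cA_k$ be abelian schemes over $U$ with geometrically simple generic fibers. Let $\cA$ be their fiber product and let $Z\neq\cA$ be a closed subset. There is a dense open set $U'\subseteq U$ such that, for $t\in U'(\Qb)$, the fiber $Z_t$ contains no product $H_1\times\dots\times H_k$ of algebraic subgroups $H_i\subseteq\cA_{i,t}$ of positive dimension.
\end{lem}

\begin{proof}
Let $k=1$. The closed set $Z'=\bigcap_{e\geq1}[e]^{-1}Z$ is mapped into itself by every multiplication map $[e]$. It contains every subgroup of a fiber which lies in $Z$. So it is enough to show that the geometric generic fiber of $Z'$ is finite. We may assume that it is nonempty.

Let $d$ be the dimension of this fiber. Multiplication by $2$ acts on the finite set of its components of dimension $d$. Hence there is such a component $X$ with $[e]X=X$ for arbitrarily large $e$. For a symmetric ample divisor $\Theta$ we have $[e]^*\Theta\sim e^2\Theta$, so the projection formula shows that $[e]:X\to X$ has degree $e^{2d}$. This degree is also the number of $e$-torsion points in the stabilizer of $X$. The stabilizer is finite, because $X$ is a proper subvariety of a simple abelian variety. Hence $d=0$.

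For $k>1$ put $\cA'=\cA_1\times_U\dots\times_U\cA_{k-1}$, and regard $\cA$ as an abelian scheme over $\cA'$. Its generic fiber is geometrically simple. By the case $k=1$ there is a closed set $Z_1\neq\cA'$ outside which no fiber of $Z\to\cA'$ contains a subgroup of positive dimension. If $H_1\times\dots\times H_k\subseteq Z$, then $H_1\times\dots\times H_{k-1}\subseteq Z_1$. The lemma follows by induction on $k$.
\end{proof}

\end{document}
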